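\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\ub}{\bar u}
\newcommand{\pb}{\bar p}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{D'Alembert's paradox for Euler flows with local energy dissipation}
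\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which forces a stationary, locally dissipative weak solution of the incompressible Euler equations can exert on a smooth body in a uniform stream in $\R^3$. If the deviation from the stream lies in $L^{5/2}$, the force vanishes. If it lies in $L^q$ for some $q\in(5/2,3)$, the possible forces are exactly zero and those with positive drag, and the power of the drag equals the anomalous dissipation. In fact every smooth wall pressure with positive drag occurs. The flows we construct have no skin friction and are irrotational outside a wake which obeys the classical $x^{1/3}$ similarity law. Every such wall pressure is also reached, in logarithmic time, from initial data arbitrarily close in $L^2$ to the potential flow. The constructions use the idea of Gebhard and Kolumb\'an of making the energy flux an unknown of the differential inclusion.
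\end{abstract}

\section{Introduction}

D'Alembert's paradox is the oldest conflict between the theory of ideal fluids and observation \cite{dA,GPF}. Let $B\subset\R^3$ be a body, that is, the closure of a non-empty bounded open set with smooth boundary such that $\Omega:=\R^3\setminus B$ is connected. We choose units in which the density is $1$, the stream at infinity is $e_1$, and $B\subset\{|x|\le 1/2\}$. Let $n$ be the unit normal pointing into $B$. The potential flow $U$ is the harmonic gradient field with $U\cdot n=0$ on $\partial\Omega$ and $U-e_1=O(|x|^{-3})$. Its pressure $p_U=\frac12(1-|U|^2)$ exerts no force on the body. Measured drag coefficients of bluff bodies, in contrast, do not appear to vanish at large Reynolds numbers. According to the classical similarity law \cite{Swain}, the body leaves a turbulent wake of width $x_1^{1/3}$ with velocity deviations of size $x_1^{-2/3}$.

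Following Onsager \cite{Onsager}, it has been proposed that such flows are described by weak solutions of the Euler equations
\begin{equation}\label{eq:euler}
\partial_tu+\divv(u\otimes u)+\nabla p=0,\qquad \divv u=0,
\end{equation}
which satisfy the local energy inequality of Duchon and Robert \cite{DR},
\begin{equation}\label{eq:lei}
\partial_t\tfrac12|u|^2+\divv\left(\left(\tfrac12|u|^2+p\right)u\right)=-\nu\le0,
\end{equation}
and that the work done against the drag is lost to the measure $\nu$. See Hoffman and Johnson \cite{HJ}, Eyink \cite{Eyink21,Eyink24}, and Quan and Eyink \cite{QE1,QE2,EQ}. We impose the boundary conditions
\begin{equation}\label{eq:bc}
u\cdot n=0,\qquad (u\otimes u+p\id)n=Pn\qquad\text{on }\partial\Omega .
\end{equation}
The second one excludes skin friction and defines the wall pressure $P$. A bounded weak solution of \eqref{eq:euler}--\eqref{eq:bc} is called a \emph{dissipative flow}, see Definition \ref{def:sol}. It exerts the force
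\[
F:=\int_{\partial\Omega}Pn\,dS,
\]
with drag $F_1$ and lift $(F_2,F_3)$.

The proposal requires that there exist dissipative flows past a body which return to the free stream at infinity and have non-zero drag. The rigorous results in \cite{QE1,QE2} describe such flows assuming that they exist. To our knowledge no example has been available for any smooth body. In this article we construct them for every body, and we determine which forces can occur.

We write $x=(x_1,x')$, $\jx=(1+|x|^2)^{1/2}$ and
\begin{gather*}
\delta(x):=\dist(x,B),\qquad \ell(x):=\jx^{1/3}+\dist(x,\R_+e_1),\\
\cT:=\left\{x:\ x_1>-11,\ |x'|^2<8\left((x_1+12)^{2/3}-1\right)\right\}.
\end{gather*}

\begin{theorem}\label{thm:steady}
Let $B$ be any body and let $P\in C^\infty(\partial\Omega)$ satisfy $F_1>0$. There are infinitely many stationary dissipative flows $(u,p)$ with wall pressure $P$ and the following properties.
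\begin{enumerate}
\item[(i)] $p\in C(\overline\Omega)$, $p=P$ on $\partial\Omega$, and $|u|\le C\delta^{1/4}$.
\item[(ii)] $|u-e_1|+|p|\le C\ell^{-2}$. In particular $u\to e_1$ uniformly at infinity and $u-e_1\in L^{5/2,\infty}\cap L^\infty$.
\item[(iii)] The flow is smooth and irrotational outside $\overline\cT$.
\item[(iv)] $\nu\in L^1(\Omega)$ and $\int_\Omega\nu\,dx=F_1$.
\end{enumerate}
\end{theorem}

Neither the integrability in (ii) nor the condition $F_1>0$ can be improved.

\begin{theorem}\label{thm:rigid}
Let $(u,p)$ be a stationary dissipative flow.
\begin{enumerate}
\item[(i)] With a universal constant $C$ we have
\begin{equation}\label{eq:bound}
|F|\le C\lim_{r\to\infty}\|u-e_1\|_{L^{5/2,\infty}(|x|>r)}^{5/3}.
\end{equation}
In particular $F=0$ if $u-e_1\in L^{5/2}(\Omega)$.
\item[(ii)] If $u-e_1\in L^q(\Omega)$ for some $q<3$, then $F_1=\nu(\overline\Omega)\geq0$. If moreover $F_1=0$, then $F=0$.
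\end{enumerate}
\end{theorem}

The wall pressure $P=-F\cdot x/|B|$ produces the force $F$, and $U$ produces none. We therefore obtain a complete classification.

\begin{corollary}\label{cor:forces}
Let $1<q<3$. For every body, the set of forces exerted by stationary dissipative flows with $u-e_1\in L^q(\Omega)$ is
\[
\{0\}\quad\text{if }q\le\tfrac52,\qquad\quad \{0\}\cup\{F\in\R^3:F_1>0\}\quad\text{if }q>\tfrac52 .
\]
\end{corollary}

An objection to the proposal, discussed in \cite{QE2,EQ}, is weak-strong uniqueness: in the absence of skin friction, a dissipative flow starting from $U$ should remain $U$. The next result shows that arbitrarily small perturbations escape this conclusion.

\begin{theorem}\label{thm:unsteady}
Let $B$ and $P$ be as in Theorem \ref{thm:steady}. There is $C>0$ such that for every $\varepsilon\in(0,1/2)$ there exists a dissipative flow on $(0,\infty)\times\Omega$ whose initial datum satisfies $\|u_0-U\|_{L^2(\Omega)}\le\varepsilon$ and whose wall pressure equals $P$ for all $t\ge C\log(1/\varepsilon)$. Its pressure is continuous up to the wall, $u-U\in L^\infty_{loc}([0,\infty);L^2(\Omega))$, and $|u-U|\le C_T\delta^{1/4}$ for $t\le T$.
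\end{theorem}

\begin{remark}
a) By Theorem \ref{thm:steady} (i) the stationary flows attain the no-slip condition continuously, and the force comes from a continuous pressure. The drag is thus not an artefact of a weak boundary condition.

b) Bound \eqref{eq:bound} is invariant under scaling. For a stream of speed $V$ its right-hand side acquires the factor $V^{1/3}$. The wake of the similarity law lies exactly in the critical space $L^{5/2,\infty}$.

c) Our solutions are merely bounded in the wake, and we do not claim that they are limits of Navier--Stokes flows. Corollary \ref{cor:forces} shows that the balance laws alone neither select nor bound the drag coefficient.

d) In Theorem \ref{thm:unsteady} the datum $u_0$ is produced by the construction. The fluctuations occupy all of $\Omega$, and the free stream is attained in the $L^2$ sense only.
\end{remark}

\subsection{The associated differential inclusion}

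As in the work of Gebhard and Kolumb\'an \cite{GK22,GK25}, we introduce the energy flux $H$ as an unknown of its own. For given $p$ and $\nu$, equations \eqref{eq:euler}, \eqref{eq:lei} become the linear system
\begin{equation}\label{eq:linear}
\partial_tu+\divv M=-\nabla p,\qquad \divv u=0,\qquad \tfrac12\partial_t\tr M+\divv H=-\nu
\end{equation}
for $z=(u,M,H)$ with values in $\cZ:=\R^3\times\R^{3\times3}_{sym}\times\R^3$, together with the constraint $z=z_p(u)$, where
\[
z_p(a):=\left(a,\ a\otimes a,\ \left(\tfrac12|a|^2+p\right)a\right).
\]
The observation we take from \cite{GK25} is that the relaxed constraint puts no restriction on $H$, as long as large velocities are allowed. In our setting this lets the energy which the drag supplies near the body be carried to every part of the wake. We need a pointwise quantitative form of this observation, because the velocities must decay along the wake and at the wall.

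\subsection{Statement of results 1 -- Convex integration}

Let $Q=\Omega$ in the stationary case, where all time derivatives are omitted, and $Q=(0,\infty)\times\Omega$ otherwise. In the second case bounds and constants are understood locally uniformly in $t\ge0$. Matrices carry the Frobenius norm, and $(\divv S)_i=\partial_jS_{ij}$.

\begin{definition}\label{def:sub}
A \emph{mean flow} consists of bounded fields $\ub\in C^\infty(\overline Q)$ and $\pb,S\in C(\overline Q)$, with $S$ symmetric, such that $\ub\cdot n=0$ and $S=0$ on the wall and
\begin{equation}\label{eq:reynolds}
\partial_t\ub+\divv(\ub\otimes\ub+S)+\nabla\pb=0,\qquad\divv\ub=0\qquad\text{in }\mathcal D'(Q).
\end{equation}
Its \emph{production} is $g:=-S:\nabla\ub$. A \emph{subsolution} is a mean flow together with a bounded function $k\in C(\overline Q)$, vanishing on the wall, and a field $Z\in C(\overline Q;\R^3)$ such that
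\begin{equation}\label{eq:k}
k\ge3|S|,\qquad |Z|\le Ck,\qquad \nu:=g-\partial_tk-\divv Z\ge0\quad\text{in }\mathcal D'(Q).
\end{equation}
The set $\cU:=\{k>0\}\cap Q$, assumed non-empty, is the \emph{turbulent zone}.
\end{definition}

Here $k$ is the kinetic energy of the fluctuations and $Z$ is its flux. No sign is required of $S$.

\begin{theorem}\label{thm:CI}
Given a subsolution, set $p:=\pb+\frac13\tr S-\frac23k$. There are infinitely many $u$ such that $(u,p)$ is a dissipative flow with wall pressure $\pb|_{\partial\Omega}$ and dissipation measure $\nu$, with $u=\ub$ outside $\cU$, and with
\begin{equation}\label{eq:gamma}
|u-\ub|\le\gamma:=2\sqrt k+6\,\frac{|Z-k\ub|}{k}\qquad\text{a.e. in }\cU .
\end{equation}
In the time-dependent case they also satisfy, for almost every $t$,
\begin{equation}\label{eq:L2}
\int_\Omega|u-U|^2\,dx\le\int_\Omega|\ub-U|^2+2k\,dx .
\end{equation}
\end{theorem}

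\subsection{Statement of results 2 -- Subsolutions}

Most of the work lies in the next two statements. In both, $P$ is as in Theorem \ref{thm:steady}.

\begin{proposition}\label{prop:steady}
There is a stationary subsolution with turbulent zone $\cT\cap\Omega$ and $\pb=P$ on $\partial\Omega$, such that $\ub$ vanishes near $B$, $(\ub,\pb)$ is a smooth irrotational flow outside $\overline\cT$, $\nu\in L^1(\Omega)$ has integral $F_1$, and
\[
|\ub-e_1|+|\pb|\le C\ell^{-2}\ \text{ in }\Omega,\qquad\gamma\le C\min\{\delta^{1/4},\ell^{-2}\}\ \text{ in }\cT\cap\Omega .
\]
\end{proposition}

\begin{proposition}\label{prop:unsteady}
There is $C\geq 1$ such that for every $\eta\in(0,1/2)$ there exists a time-dependent subsolution with $\ub=U$ near $B$, with $\pb=P$ on $\partial\Omega$ for $t\ge C\log(1/\eta)$, and with $\gamma\le C_T\delta^{1/4}$ for $t\le T$. The right-hand side of \eqref{eq:L2} is locally bounded in $t$, and is at most $C\eta$ for $t\le1$.
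\end{proposition}

Theorem \ref{thm:steady} follows from Proposition \ref{prop:steady} and Theorem \ref{thm:CI}. Note that $|\{\ell<r\}|\le Cr^5$, so that $\ell^{-2}\in L^{5/2,\infty}$. For Theorem \ref{thm:unsteady}, apply Theorem \ref{thm:CI} to Proposition \ref{prop:unsteady} with $\eta=\varepsilon^2/C$. Pick a Lebesgue point $t_0\in(0,1)$ of $t\mapsto u(t)\in L^2_{loc}(\overline\Omega)$ at which \eqref{eq:L2} holds. Then $u(t_0+\cdot)$ is a dissipative flow with initial datum $u(t_0)$, and it has the stated properties.

\subsection{Related results}

\subsubsection{Drag in ideal fluids}
The free streamline flows of Helmholtz and Kirchhoff, see \cite{BZ,GLS}, are stationary weak solutions with drag. They dissipate no energy and contain an infinite region of dead water. Their velocity does not tend to $e_1$, and $u-e_1$ lies in no $L^q$ with $q<\infty$.

The identity between drag and dissipation in Theorem \ref{thm:rigid} (ii) is a stationary relative of the balances derived in \cite{Eyink21,QE1} from the Josephson--Anderson relation. On the basis of computations, Hoffman and Johnson \cite{HJ} argued that the potential flow is unstable and develops into a turbulent Euler flow with slip and with drag. Theorem \ref{thm:unsteady} proves a statement of this kind in the class of dissipative flows. It makes no claim about their instability mechanism.

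\subsubsection{Local energy inequality and stationary solutions}
The treatment of the Euler equations as a differential inclusion is due to De Lellis and Sz\'ekelyhidi \cite{DS09,DS10}, and Section \ref{sec:CI} follows their Baire category scheme. The energy flux was added to the inclusion in \cite{GK22,GK25} and by Markfelder \cite{Markfelder}; see \cite{BMT} for a general framework. Locally dissipative solutions of higher regularity, without boundaries, are constructed in \cite{DK,GKN}. Existence of solutions obeying the global energy inequality, for all $L^2$ data on the torus, is proved in \cite{Adm26}.

Stationary weak solutions on the torus were constructed by Choffrut and Sz\'ekelyhidi \cite{CS}, without regard to \eqref{eq:lei}. From them we take the fact that time-independent oscillations suffice in three dimensions.

\subsubsection{Boundaries}
Bardos, Sz\'ekelyhidi and Wiedemann \cite{BSW} for an annulus, and Vasseur and Yang \cite{VY} for a channel, exhibited solutions with the global energy inequality that separate from a smooth shear flow at the wall. These examples rely on the symmetry of the domain and on a tangential momentum flux through the wall, which \eqref{eq:bc} forbids. Conditional weak-strong uniqueness of $U$ is proved in \cite{QE2}.

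\section{Convex integration via the Tartar framework}\label{sec:CI}

We write $y=x$ in the stationary case and $y=(t,x)$ otherwise. The perturbations will be compactly supported solutions of
\begin{equation}\label{eq:hom}
\partial_tu'+\divv M'=0,\qquad\divv u'=0,\qquad\tfrac12\partial_t\tr M'+\divv H'=0 .
\end{equation}

\subsection{Localized plane waves}

\begin{lemma}\label{lem:waves}
Let $\bar z$ be a multiple of $z_p(a_1)-z_p(a_2)$, where $p\in\R$ and $a_1,a_2\in\R^3$, and let $\chi=\chi(y)$ be smooth with compact support. There are a unit vector $\xi\in\R^3$ and smooth solutions $z'_\lambda$ of \eqref{eq:hom}, supported in the support of $\chi$, with
\[
z'_\lambda=\bar z\,\chi\cos(\lambda\xi\cdot x)+O(\lambda^{-1})\qquad\text{uniformly as }\lambda\to\infty .
\]
\end{lemma}

\begin{proof}
Choose $\xi$ orthogonal to $a_1$ and $a_2$. Then $\bar z=(a,A,h)$ satisfies $a\cdot\xi=h\cdot\xi=0$ and $A\xi=0$. The matrix operator $\Pi:=\Delta\id-\nabla\otimes\nabla$ is symmetric and $\divv\Pi=0$. For a scalar function $\Psi$ let $V:=\Pi a\Psi$ and $W:=\Pi A\Pi\Psi$. Both are divergence-free, and $W$ is symmetric. Put
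\[
u'=\Delta^2V,\quad M'=\Delta W-\partial_t\Delta(\nabla V+\nabla V^T),\quad H'=\Delta^2\Pi h\Psi-\tfrac12\partial_t\nabla\tr W .
\]
We have $\divv M'=-\partial_t\Delta^2V$ and $\tr M'=\Delta\tr W$, so \eqref{eq:hom} holds. All operators are homogeneous of order six. Take $\Psi=-\lambda^{-6}\chi\cos(\lambda\xi\cdot x)$. Every term in which a derivative falls on $\chi$, and in particular every term containing $\partial_t$, is $O(\lambda^{-1})$. The remaining terms add up to $\bar z\chi\cos(\lambda\xi\cdot x)$, because $\id-\xi\otimes\xi$ leaves $a$, $A$ and $h$ unchanged.
\end{proof}

\subsection{The convex hull}

The following lemma is our quantitative version of the freedom of the energy flux found in \cite[Proposition 2.2]{GK25}.

\begin{lemma}\label{lem:hull}
Let $p\in\R$, $a_0,q\in\R^3$, and let $R$ be positive definite with extreme eigenvalues $\lambda_{min},\lambda_{max}$. If $\gamma>\sqrt{3\lambda_{max}}+2|q|/\lambda_{min}$, then
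\begin{equation}\label{eq:point}
\left(a_0,\ a_0\otimes a_0+R,\ \left(\tfrac12|a_0|^2+\tfrac12\tr R+p\right)a_0+Ra_0+q\right)
\end{equation}
lies in the interior of the convex hull of $\{z_p(a):|a-a_0|\le\gamma\}$.
\end{lemma}

\begin{proof}
Let $\xi_1,\xi_2,\xi_3$ be an orthonormal eigenbasis of $R$ with eigenvalues $\lambda_i$. Define $\alpha_i,\beta_i>0$ by
\[
\alpha_i\beta_i=3\lambda_i,\qquad\alpha_i-\beta_i=2\,q\cdot\xi_i/\lambda_i .
\]
Then $\alpha_i,\beta_i\le\sqrt{3\lambda_{max}}+2|q|/\lambda_{min}$. Let $b$ be the random vector equal to $\alpha_i\xi_i$ with probability $\frac{\beta_i}{3(\alpha_i+\beta_i)}$ and to $-\beta_i\xi_i$ with probability $\frac{\alpha_i}{3(\alpha_i+\beta_i)}$. Then
\[
\mathbb Eb=0,\qquad\mathbb E\,b\otimes b=R,\qquad\tfrac12\mathbb E|b|^2b=\tfrac16\sum_i\alpha_i\beta_i(\alpha_i-\beta_i)\xi_i=q .
\]
Hence $\mathbb Ez_p(a_0+b)$ is the point \eqref{eq:point}. The map from $(a_0,R,q)$ to \eqref{eq:point} is a homeomorphism onto the open set $\{M>u\otimes u\}\subset\cZ$. Since the assumption on $\gamma$ is strict, all nearby points lie in the same hull.
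\end{proof}

We also recall the argument of \cite[Lemma 6]{DS10}.

\begin{lemma}\label{lem:seg}
Let $K\subset\cZ$ be compact and $z\in\operatorname{int}K^{co}$. There is a multiple $\bar z$ of a difference of two points of $K$ with $[z-\bar z,z+\bar z]\subset\operatorname{int}K^{co}$ and $|\bar z|\ge\dist(z,K)/24$.
\end{lemma}

\begin{proof}
As $\dim\cZ=12$, we can write $z$ as a convex combination $\sum_{i=0}^{12}\mu_iz_i$ with $z_i\in K$ and $\mu_0$ the largest weight. Let $j$ maximize $\mu_j|z_j-z_0|$. Then $z\pm\mu_j(z_j-z_0)\in K^{co}$ and $|z-z_0|\le12\mu_j|z_j-z_0|$. Take $\bar z=\frac12\mu_j(z_j-z_0)$.
\end{proof}

\subsection{Conclusion}

Testing \eqref{eq:reynolds} with multiples of $\ub$ and of $\bar w:=\ub-e_1$ shows that every mean flow satisfies
\begin{align}
\partial_t\tfrac12|\ub|^2+\divv\left(\left(\tfrac12|\ub|^2+\pb\right)\ub+S\ub\right)&=-g,\label{eq:mean1}\\
\partial_t\tfrac12|\bar w|^2+\divv\left(\tfrac12|\bar w|^2\ub+\pb\bar w+S\bar w\right)&=-g.\label{eq:mean2}
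\end{align}
The two fluxes are continuous up to the wall, where their normal components are $0$ and $-\pb n_1$ respectively.

\begin{proof}[Proof of Theorem \ref{thm:CI}]
\textbf{Step 1. The starting point.} Let $R:=S-\frac13(\tr S)\id+\frac23k\id$ and $q:=Z-k\ub$. Then
\[
\tr R=2k,\qquad R+p\id=S+\pb\id,\qquad\tfrac k3\id\le R\le k\id .
\]
Let $z_0(y)$ be the point \eqref{eq:point} with $a_0=\ub$. Its last component equals $(\frac12|\ub|^2+\pb)\ub+S\ub+Z$. By \eqref{eq:reynolds}, \eqref{eq:k} and \eqref{eq:mean1}, $z_0$ solves \eqref{eq:linear}. All fields are continuous up to the wall, where $S$, $k$ and $Z$ vanish. Cutting off test functions near the wall, we see that $z_0$ satisfies the identities of Definition \ref{def:sol} with $P=\pb$, once the nonlinear expressions there are replaced by the components of $z_0$. Outside $\cU$ we have $z_0=z_p(\ub)$.

For $y\in\cU$ let
\[
K_y:=\left\{z_{p(y)}(\ub(y)+\gamma(y)b):\ |b|\le1\right\}.
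\]
These sets depend continuously on $y$ and are uniformly bounded on bounded subsets of $\cU$. Lemma \ref{lem:hull} gives $z_0(y)\in\operatorname{int}K_y^{co}$. The set of pairs $(y,z)$ with $z\in\operatorname{int}K^{co}_y$ is open. Indeed, such a $z$ is interior to a simplex whose vertices are convex combinations of points of $K_y$, and for fixed values of $b$ these points move continuously with $y$.

\textbf{Step 2. Perturbations.} Let $\cX_0$ be the set of all $z=z_0+z'$ such that $z'\in C_c^\infty(\cU;\cZ)$ solves \eqref{eq:hom} and $z(y)\in\operatorname{int}K^{co}_y$ for all $y\in\cU$. Let $\cX$ be its weak closure in $L^2(\cU,\varpi\,dy)$, where $\varpi(y):=e^{-|y|}/(1+\max_{z\in K_y}|z|^2)$. Then $\cX$ is convex, and it is compact and metrizable in the weak topology. Put $I(z):=\int_\cU\dist(z,K_y)^2\varpi\,dy$.

We claim that every weak neighbourhood of any $z\in\cX_0$ contains some $\tilde z\in\cX_0$ with $\|\tilde z-z\|^2\ge cI(z)$, where $c>0$ is universal. At a point $y_0\in\cU$ take $\bar z$ from Lemma \ref{lem:seg}. For $y$ in any sufficiently small ball around $y_0$, a fixed neighbourhood of the segment $z(y)+[-\bar z,\bar z]$ lies in $\operatorname{int}K^{co}_y$, and $|\bar z|\ge\dist(z(y),K_y)/48$. By Vitali's covering theorem, finitely many disjoint such balls carry half of $I(z)$. On each of them add a wave from Lemma \ref{lem:waves}, with $0\le\chi\le1$, with $\chi=1$ on most of the ball, and with $\lambda$ large. This proves the claim.

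\textbf{Step 3. Baire category.} The identity from $\cX$ with the weak topology to $L^2(\varpi\,dy)$ is a pointwise limit of finite rank projections. Its points of continuity are therefore dense. Let $z$ be one, and let $z_j\in\cX_0$ converge weakly to $z$. By Step 2 there are $\tilde z_j\rightharpoonup z$ with $\|\tilde z_j-z_j\|^2\ge cI(z_j)$. Both sequences converge strongly, so $I(z)=0$. Thus $z=z_p(u)$ with $|u-\ub|\le\gamma$ almost everywhere. Since $I(z_0)>0$, the convex set $\cX$ has more than one point, and there are infinitely many such $u$.

For every $z\in\cX$ the difference $z-z_0$, extended by zero, solves \eqref{eq:hom} on the whole space. Hence $(u,p)$ satisfies Definition \ref{def:sol} with the same $P$ and $\nu$ as $z_0$.

Finally, consider the time-dependent case and $z=z_0+z'\in\cX_0$. By \eqref{eq:hom} we have $\int\tr M'\,dx=0$ for all $t$. Also $\int u'\cdot U\,dx=0$, since $U$ is a gradient. Therefore
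\[
\int_\Omega\tr M-2u\cdot U+|U|^2\,dx=\int_\Omega|\ub-U|^2+2k\,dx .
\]
The left integrand is affine in $z$, and it is non-negative because $M\ge u\otimes u$ on $K_y^{co}$. The inequality ``$\le$'' thus passes to weak limits, which gives \eqref{eq:L2}.
\end{proof}

\section{Application to flow past a body}

We fix $\zeta\in C_c^\infty(\{|x|<1\})$ with $0\le\zeta\le1$ and $\zeta=1$ on $\{|x|\le3/4\}$. We also fix an even $\chi\in C_c^\infty(-2,2)$, non-increasing on $\R_+$ and equal to $1$ on $[-1,1]$, and set
\[
\chi_{L,W}(x):=\chi(x_1/L)\,\chi(|x'|/W).
\]
The \emph{force} and \emph{torque} of a vector field $f$ are $\int f\,dx$ and $\int x\times f\,dx$. For compactly supported $A$ the field $\curl A$ has force $0$ and torque $2\int A\,dx$. Hence any force and torque can be realized by a smooth field supported in a given ball.

\subsection{The divergence equation in the wake}

Let $\cC:=\{x_1\ge1,\ |x'|\le x_1^{1/3}\}$ be the core of the wake. We write $f\in\cS^\kappa$ if $f$ is smooth on $\R^3$, supported in $\cC$, and
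\[
|\partial_1^j\partial_{x'}^\alpha f|\le C_{j,\alpha}\,x_1^{\kappa-j-|\alpha|/3}\qquad\text{for all }j,\alpha .
\]
We say that $h\in C^\infty(\R)$ has \emph{order} $\mu$ if it vanishes on $(-\infty,1]$ and $|h^{(j)}(s)|\le C_js^{\mu-j}$ for $s\geq1$ and all $j$. For $f\in\cS^\kappa$ the function $[f](s):=\int f(s,x')\,dx'$ has order $\kappa+\frac23$. Fix a smooth $\beta$ with compact support in the unit disc and integral $1$, and let $b(x):=x_1^{-2/3}\beta(x_1^{-1/3}x')$ for $x_1>0$. If $h$ has order $\mu$, then $hb:=h(x_1)b(x)\in\cS^{\mu-2/3}$ and $[hb]=h$.

\begin{lemma}\label{lem:slice}
Let $f\in\cS^\kappa$ and $[f]=h'$, where $h$ has order $\kappa+\frac53$. Then $f=\partial_1(hb)+\partial_2Y_2+\partial_3Y_3$ with $Y_2,Y_3\in\cS^{\kappa+1/3}$.
\end{lemma}

\begin{proof}
The function $f-\partial_1(hb)$ lies in $\cS^\kappa$ and has zero integral over every cross-section. In the variables $s=x_1$, $\xi=x_1^{-1/3}x'$, membership in $\cS^\kappa$ means that all derivatives $(s\partial_s)^j\partial_\xi^\alpha$ are $O(s^\kappa)$. For each $s$ apply the Bogovski\u{\i} operator of the unit disc in $\xi$, see Appendix \ref{sec:app}. It commutes with $s\partial_s$. Multiplying the result by $s^{1/3}$ gives $(Y_2,Y_3)$.
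\end{proof}

A symmetric stress of size $x_1^{-4/3}$ is too weak to carry a fixed torque down the wake. The next lemma lets the stream convect it instead.

\begin{lemma}\label{lem:wake}
Let $f\in\cS^{-5/3}$ be a vector field with $[f]=h'$, where $h$ has order $-\frac23$. Then
\[
f=\partial_1v+\divv S
\]
with a divergence-free $v\in\cS^{-2/3}$ and a symmetric $S\in\cS^{-4/3}$.
\end{lemma}

\begin{proof}
Applying Lemma \ref{lem:slice} to each component gives $f=\divv T$ with a matrix $T\in\cS^{-4/3}$. Let $T^s$ and $T^a$ be its symmetric and antisymmetric parts. The primitive of $[T^a]$ has order $\frac13$. A second application of Lemma \ref{lem:slice} gives
\[
T^a_{ij}=\partial_1A_{ij}+\partial_kc_{ijk},\qquad A\in\cS^{-1/3},\quad c\in\cS^{-1},
\]
where $A$ and $c$ are antisymmetric in $i,j$. The field $v:=\divv A\in\cS^{-2/3}$ is divergence-free. With $\Sigma(c)\in\cS^{-4/3}$ from \eqref{eq:Sigma} we obtain $f=\partial_1v+\divv(T^s+\Sigma(c))$.
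\end{proof}

\subsection{The stationary mean flow}\label{sec:mean}

\textbf{Step 1. The far field.} Let $h_0\in C^\infty(\R)$ vanish on $(-\infty,1]$ and equal $1$ on $[2,\infty)$. With $\Gamma(x)=-1/(4\pi|x|)$ define
\[
m:=-Fh_0b\in\cS^{-2/3},\qquad\varphi:=\partial_i\Gamma*m_i,\qquad w_0:=m-\nabla\varphi .
\]
Then $\divv w_0=0$. We claim that
\begin{equation}\label{eq:phi}
|\partial_1^j\partial_{x'}^\alpha\nabla\varphi|\le C_{j,\alpha}\,\jx^{-j}\ell^{-2-|\alpha|}\qquad\text{on }\R^3 .
\end{equation}
Split $m$ smoothly into pieces $m_s$ supported in $s\le x_1\le4s$, with $s\ge\frac12$ dyadic. Then $\|m_s\|_{L^1}\lesssim s$. If $\jx\notin[s/100,100s]$, the distance from $x$ to the support of $m_s$ is comparable to $\max\{s,\jx\}$. These pieces contribute at most
\[
C\sum_ss\max\{s,\jx\}^{-3-j-|\alpha|}\lesssim\jx^{-2-j-|\alpha|},
\]
which suffices since $\ell\lesssim\jx$. There remain boundedly many pieces, with $s\approx\jx$. For these we put $\partial_1^j$ on $m_s$, which gains $s^{-j}$. Let $r:=\dist(x,\R_+e_1)$. If $r\ge4s^{1/3}$, the contribution is at most
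\[
Cs^{-j}\int_\R(r+|\tau|)^{-3-|\alpha|}\,d\tau\lesssim s^{-j}r^{-2-|\alpha|}.
\]
If $r<4s^{1/3}$, we write it as $\nabla\Gamma*\partial_1^j\partial_{x'}^\alpha\divv m_s$. The integral of $|x-\cdot|^{-2}$ over a cylinder of radius $2s^{1/3}$ is $O(s^{1/3})$. This gives the bound $Cs^{1/3}s^{-1-j-|\alpha|/3}$ and proves \eqref{eq:phi}. Since $\ell\approx x_1^{1/3}$ on $\cC$, the same bounds hold for $w_0$.

Let $u_0:=e_1+w_0$, $p_0:=\partial_1\varphi-\frac12|\nabla\varphi|^2$ and $G:=w_0\otimes w_0-\frac12|\nabla\varphi|^2\id$. Then
\[
f_0:=\divv(u_0\otimes u_0+p_0\id)=\partial_1m+\divv G .
\]
Outside $\cC$ we have $m=0$ and $\Delta\varphi=0$, hence $f_0=0$. Thus $f_0\in\cS^{-5/3}$ by \eqref{eq:phi}. Moreover $|\partial_1^jG|\lesssim\jx^{-j}\ell^{-4}$, and therefore
\begin{equation}\label{eq:f0}
[f_0]=\left(-Fh_0+[Ge_1]\right)',\qquad\left|[Ge_1]^{(j)}(s)\right|\lesssim(1+|s|)^{-2/3-j}\quad\text{on }\R .
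\end{equation}

\textbf{Step 2. The body.} Write $u_0=\curl A$ in the unit ball, and let $\tilde P$ be a smooth extension of $P$. Set
\[
u_1:=u_0-\curl(\zeta A),\qquad\pb:=(1-\zeta)p_0+\zeta\tilde P .
\]
Then $u_1=0$ near $B$. In $\Omega$ we have $\divv(u_1\otimes u_1+\pb\id)=f_0+f_N$, where $f_N$ is smooth on $\overline\Omega$ and supported in the unit ball. Since $f_0=0$ in that ball, $u_0\otimes u_0+p_0\id$ has zero total flux through the unit sphere. The divergence theorem gives
\[
\int_\Omega f_N\,dx=\int_{\partial\Omega}Pn\,dS=F .
\]
Choose a smooth $f_*$, supported in $\{|x-2e_1|\le\frac12\}\subset\cC$, with the same force and torque as $f_N$. On $N:=\{|x|<4\}\setminus B$, Lemma \ref{lem:symdiv} provides $S_N$ with $\divv S_N=f_N-f_*$.

\textbf{Step 3. The wake.} By \eqref{eq:f0} we have $[f_0+f_*]=h'$ with
\[
h(s):=-Fh_0(s)+[Ge_1](s)+\int_{x_1<s}f_*\,dx .
\]
This function is constant for $s\le1$ and tends to $0$ as $s\to-\infty$, so it vanishes for $s\le 1$. For $s\ge3$ it equals $[Ge_1]$. Hence it has order $-\frac23$, and Lemma \ref{lem:wake} yields $f_0+f_*=\partial_1v+\divv S_\cC$. Define
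\[
\ub:=u_1-v,\qquad S:=v\otimes w_0+w_0\otimes v-v\otimes v-S_N-S_\cC .
\]
On $\cC$ we have $u_1=e_1+w_0$, and $\divv(v\otimes e_1+e_1\otimes v)=\partial_1v$. It follows that
\[
\divv(\ub\otimes\ub+S+\pb\id)=f_0+f_N-\partial_1v-\divv(S_N+S_\cC)=0 .
\]
So $(\ub,\pb,S)$ is a mean flow. The stress $S$ is supported in $\overline N\cup\cC$, and outside this set $(\ub,\pb)$ is a smooth potential flow. Furthermore
\begin{equation}\label{eq:est}
|\ub-e_1|+|\pb|\lesssim\ell^{-2},\qquad|S|\lesssim\min\{1,\delta\}^{1/2}\jx^{-4/3},\qquad|g|\lesssim\jx^{-7/3},
\end{equation}
where we used $|\nabla\ub|\lesssim\jx^{-1}$ on $\overline N\cup\cC$. In particular $g\in L^1(\Omega)$.

The flux in \eqref{eq:mean2} is $O(\ell^{-4})$, and $\int\ell^{-4}\,dx'\lesssim(1+|x_1|)^{-2/3}$. We test \eqref{eq:mean2} with $\chi_{L,W}$ and let first $W\to\infty$ and then $L\to\infty$. Only the boundary term survives, and we get
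\begin{equation}\label{eq:production}
\int_\Omega g\,dx=F_1>0 .
\end{equation}

\subsection{The turbulent energy and its flux}

\begin{proof}[Proof of Proposition \ref{prop:steady}]
It remains to choose $k$ and $Z$. Write $s:=x_1+12$ and $\Phi:=8(s^{2/3}-1)-|x'|^2$, so that $\cT=\{s>1,\ \Phi>0\}$. On $\cT$ define
\[
k_0:=\Lambda s^{-2}\Phi,\qquad X:=\left(1-\tfrac32s^{-2/3}\right)e_1+\frac{(0,x')}{2s},
\]
with a constant $\Lambda>0$, and extend $k_0$ and $k_0X$ by zero. Both are Lipschitz. In $\cT$ one computes
\begin{align*}
\divv\left(s^{-2}\Phi\left(e_1+\tfrac{(0,x')}{2s}\right)\right)&=-\tfrac83s^{-7/3}+8s^{-3},\\
-\tfrac32\partial_1\left(s^{-8/3}\Phi\right)&=4s^{-11/3}\Phi-8s^{-3}.
\end{align*}
Consequently
\begin{equation}\label{eq:divX}
\divv(k_0X)=\Lambda s^{-7/3}\left(4s^{-4/3}\Phi-\tfrac83\right).
\end{equation}
This is at most $-\frac43\Lambda s^{-7/3}$ outside the set $E:=\cT\cap\{\Phi\ge s^{4/3}/3\}$. Since $\Phi\le8s^{2/3}$, the set $E$ is a compact subset of $\cT$.

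On $\overline N\cup\cC$ we have $s^{2/3}\ge4$ and $|x'|^2\le4s^{2/3}$, hence $\Phi\ge2s^{2/3}$ and $k_0\ge2\Lambda s^{-4/3}$. By \eqref{eq:est} we can fix $\Lambda$ so large that
\[
k:=\min\{1,\delta\}^{1/2}k_0\ge3|S|\qquad\text{and}\qquad|g|\le\tfrac43\Lambda s^{-7/3}\ \text{ in }\cT\cap\Omega .
\]
The turbulent zone $\cU=\cT\cap\Omega$ is connected.

Let $Z_0:=(1-\zeta)k_0X$ and $D:=g-\divv Z_0$. The function $D$ vanishes near $B$, where $\ub=0$ and $Z_0=0$. By \eqref{eq:divX} it is non-negative outside $E\cup\{|x|\le1\}$. Thus $D\ge0$ outside a compact subset of $\cU$. It is integrable, and the flux of $Z_0$ through the cross-section at $s$ is $O(s^{-2/3})$. So $\int_\cU D\,dx=F_1>0$ by \eqref{eq:production}. Lemma \ref{lem:redis} gives a continuous $Y$ with compact support in $\cU$ and $\divv Y\le D$. With $Z:=Z_0+Y$ we obtain
\[
\nu=D-\divv Y\ge0,\qquad\int_\Omega\nu\,dx=F_1 .
\]

Finally we estimate $|Z-k\ub|/k$. It vanishes near $B$ and is bounded on compact subsets of $\cU$. At points with $|x|\ge2$ outside the support of $Y$ it equals $|X-\ub|\lesssim s^{-2/3}$. Also $\sqrt k\lesssim\min\{\delta^{1/4},s^{-2/3}\}$, and $\ell\approx s^{1/3}$ on $\cT$. This proves $|Z|\le Ck$ and the bound for $\gamma$.
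\end{proof}

\subsection{Leaving the potential flow}

In the time-dependent case the freedom of the flux reduces \eqref{eq:k} to an inequality for the total energy.

\begin{lemma}\label{lem:budget}
Let $(\ub,\pb,S)$ be a time-dependent mean flow with $|\nabla\ub|\le C_T$ and $|S|\le C_T\min\{\delta^{1/2},\jx^{-6}\}$ for $t\le T$. Suppose that $E\in C^1([0,\infty))$ and $\eta>0$ satisfy, for all $t$,
\[
E\ge\eta+3\int_\Omega|S|\,dx,\qquad E'<\int_\Omega g\,dx .
\]
Then the mean flow extends to a subsolution with $\int_\Omega k\,dx=E$ and $\gamma\le C_T\delta^{1/4}$ for $t\le T$.
\end{lemma}

\begin{proof}
Fix a smooth $\omega>0$ on $\Omega$, equal to $\delta^{1/2}$ near the wall and to $|x|^{-4}$ for large $|x|$. Choose $c>0$ with $c\int\omega\le\eta/2$.

Every $t_0\ge0$ has a neighbourhood $I$ for which there is a smooth $\kappa_I\ge0$ on $\Omega$, with bounded support and equal to a multiple of $\omega$ near the wall, such that
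\[
c\omega+\kappa_I\ge3|S(t)|,\qquad\int_\Omega c\omega+\kappa_I\,dx<E(t)\qquad\text{for }t\in I .
\]
Indeed, for large $|x|$ the term $c\omega$ alone suffices. In a thin layer at the wall we use a fixed multiple of $\omega$, whose integral over the layer is small. On the remaining compact set we approximate $3|S(t_0)|$ from above.

Patch the functions $c\omega+\kappa_I$ with a partition of unity in time. Then add a non-negative, time-dependent multiple of a fixed bump supported in $\Omega$ to achieve $\int k\,dx=E$. The resulting $k$ is $C^1$ in $Q$. For $t\le T$ it satisfies $c\omega\le k\le C_T\omega$, and $\partial_tk$ is bounded with bounded support.

Let $X$ be a bounded smooth field on $\Omega$, equal to $-\delta^{1/4}\nabla\delta$ near the wall and to $x/|x|$ for large $|x|$. Put
\[
Z_0:=\zeta k\ub+\omega X,\qquad D:=g-\partial_tk-\divv Z_0 .
\]
Near the wall $\ub\cdot\nabla\delta=O(\delta)$, and therefore $D=\frac34\delta^{-1/4}+O(1)$. For large $|x|$ we have $D=2|x|^{-5}+O(|x|^{-6})$. Moreover $\int D\,dx=\int g\,dx-E'>0$. Lemma \ref{lem:redis} with parameter $t$ gives $Y$, and $Z:=Z_0+Y$ satisfies \eqref{eq:k}. Near the wall $Z-k\ub=\omega X$, which yields the bound for $\gamma$.
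\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unsteady}]
Let $\theta:[0,\infty)\to(0,1]$ be smooth and non-decreasing, and let $r\ge1$. Both are chosen in Step 3. Constants $C$ depend only on $B$ and $P$, while $C_r$ may also depend on $r$.

\textbf{Step 1. A wide wake.} Let $\tilde P$ be a smooth extension of $P-p_U|_{\partial\Omega}$, supported in the unit ball. Since $p_U$ exerts no force, $\int_\Omega\nabla\tilde P\,dx=F$. Choose a smooth $f_*$, supported in the ball of radius $r$ around $3re_1$, which has the same force and torque as $\nabla\tilde P$ on $\Omega$ and satisfies $|f_*|\le Cr^{-3}$. Lemma \ref{lem:symdiv} on $\{|x|<5r\}\setminus B$ gives $S_*$ with
\[
\divv S_*+\nabla\tilde P=f_* .
\]
Let $\varphi_*:=\Gamma*\divv f_*$ and $v_*:=f_*-\nabla\varphi_*$. Then $\varphi_*=O(\jx^{-2})$, and $v_*$ and its derivatives are $O(\jx^{-3})$. Define
\[
v_0(t,x):=-\int_0^t\theta(\tau)\,v_*(x-(t-\tau)e_1)\,d\tau .
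\]
This field is divergence-free, it is $O(\jx^{-3})$ for bounded times, and
\begin{equation}\label{eq:v0}
(\partial_t+\partial_1)v_0-\theta\nabla\varphi_*=-\theta f_* .
\end{equation}
By the monotonicity of $\theta$, the fields $v_0$, $\partial_tv_0$ and their spatial derivatives up to order two are bounded by $C_r\theta(t)(1+\dist(x,\R_+e_1))^{-2}$.

The field $v_0$ is the Leray projection of the same integral with $f_*$ in place of $v_*$. For fixed $x$ that integrand is supported in a $\tau$-interval of length $2r$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:v0L2}
\|v_0(t)\|_{L^2}^2\le2r\|f_*\|_{L^2}^2\int_0^t\theta^2\,d\tau\le Cr^{-2}\int_0^t\theta\,d\tau .
\end{equation}

\textbf{Step 2. The mean flow.} Let $A(t,x):=-x\times\int_0^1\mu\,v_0(t,\mu x)\,d\mu$, so that $\curl A=v_0$. Fix a bump $\beta_0$ of integral $1$ supported in $\{3/4<|x|<1\}$, and set
\[
v_c:=\curl\Big(\zeta A-\beta_0\int\zeta A\,dx\Big),\qquad v:=v_0-v_c .
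\]
Then $v=0$ on $\{|x|\le3/4\}$, and $v_c$ has zero force and torque. By \eqref{eq:v0},
\[
(\partial_t+\partial_1)v-\theta\nabla\big((1-\zeta)\varphi_*\big)=-\theta f_*+f_N,
\]
where $f_N:=-(\partial_t+\partial_1)v_c+\theta\nabla(\zeta\varphi_*)$. The field $f_N$ is supported in $\{3/4\le|x|<1\}$, is bounded by $C_r\theta$, and has zero force and torque. Lemma \ref{lem:symdiv} gives $S_N$ with $\divv S_N=f_N$ and $|S_N|\le C_r\theta\min\{1,\delta\}^{1/2}$. With $w_U:=U-e_1$ define
\begin{gather*}
\ub:=U+v,\qquad\pb:=p_U+\theta\big(\tilde P-(1-\zeta)\varphi_*\big),\\
S:=\theta S_*-S_N-w_U\otimes v-v\otimes w_U-v\otimes v .
\end{gather*}
Adding the equations above to the stationary Euler equations for $U$ shows that this is a mean flow. It satisfies the bounds required in Lemma \ref{lem:budget}. Its wall pressure is $p_U+\theta(P-p_U)$, which exerts the force $\theta F$.

We integrate \eqref{eq:mean2} over $\Omega$ and use that $v$ is orthogonal to the gradient $w_U$. This gives
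\begin{equation}\label{eq:production2}
\int_\Omega g\,dx=\theta F_1-\frac{d}{dt}\tfrac12\|v\|_{L^2}^2 .
\end{equation}

\textbf{Step 3. The energy budget.} The function $\jx^{-3}(1+\dist(x,\R_+e_1))^{-2}$ is integrable, so $\int|w_U||v|\,dx\le C_r\theta$. Together with \eqref{eq:v0L2} we find
\[
3\int_\Omega|S|\,dx+\tfrac12\|v\|_{L^2}^2\le C_r\theta+Cr^{-2}\int_0^t\theta\,d\tau .
\]
Fix $r$ such that $Cr^{-2}\le F_1/4$, and then $\sigma\in(0,1]$ such that $C_r\sigma\le F_1/4$. Choose $\theta$ with $\theta(0)=\eta$, $0\le\theta'\le\sigma\theta$, and $\theta=1$ for $t\ge\sigma^{-1}(1+\log(1/\eta))$. Then $\theta\le\eta+\sigma\int_0^t\theta\,d\tau$. Hence
\[
E(t):=(C_r+1)\eta+\frac{F_1}2\int_0^t\theta\,d\tau-\tfrac12\|v\|_{L^2}^2
\]
satisfies $E\ge\eta+3\int|S|\,dx$. By \eqref{eq:production2} we also have $\int g\,dx-E'=\theta F_1/2>0$. Lemma \ref{lem:budget} now provides the subsolution. The right-hand side of \eqref{eq:L2} equals $2(C_r+1)\eta+F_1\int_0^t\theta\,d\tau$, and $\theta\le e\eta$ for $t\le1$.
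\end{proof}

\section{Restrictions on the force}

In this section $(u,p)$ is a stationary dissipative flow, extended by zero to $B$, and $w:=u-e_1$. Let $\mathfrak f$ be the surface measure $Pn\,dS$. Definition \ref{def:sol} says that on $\R^3$
\begin{equation}\label{eq:whole}
\divv u=0,\quad\divv(u\otimes u+p\id)=-\mathfrak f,\quad\divv\left(\left(\tfrac12|u|^2+p\right)u\right)=-\nu .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:rigid} (i)]
Each unit vector $e_i$ is the curl of a linear field $A$ which depends only on $x'$, namely $x_2e_3$, $x_3e_1$ or $-x_2e_1$. For $1\le W\le L$ let $\phi:=\curl(\chi_{L,W}A)$. Then $\divv\phi=0$, $\phi=e_i$ on $\{|x|<W\}$, and
\[
|\partial_1\phi|\lesssim L^{-1},\qquad|\nabla\phi|\lesssim W^{-1}.
\]
The support of $\nabla\phi$ lies in $\{|x|\ge W\}$ and has measure $O(LW^2)$. Testing \eqref{eq:whole} with $\phi$ and using $\divv w=0$ gives
\[
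F_i=\int w\cdot\partial_1\phi+w\otimes w:\nabla\phi\,dx .
\]
Let $a$ be any number larger than the limit of the norms in \eqref{eq:bound}. For large $W$, H\"older's inequality for weak Lebesgue spaces yields
\[
|F_i|\lesssim L^{-1}(LW^2)^{3/5}a+W^{-1}(LW^2)^{1/5}a^2 .
\]
With $W^3=a^{5/3}L$ and $L$ large, both terms equal $a^{5/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid} (ii)]
Since $w$ is bounded, we may assume $2<q<3$, and $w\in L^3$. By \eqref{eq:whole},
\[
-\Delta p=\divv\divv(w\otimes w)+\divv\mathfrak f .
\]
The Calder\'on--Zygmund and Liouville theorems give $p=c+p_0+p_1$, where $c$ is a constant, $p_0\in L^{3/2}(\R^3)$, and $p_1=-\Gamma*\divv\mathfrak f=O(|x|^{-2})$. As $q'>3/2$, the function $p_1$ lies in $L^{q'}$ near infinity. Therefore
\[
J:=\left(\tfrac12|w|^2+p-c\right)w\in L^1(\R^3).
\]
We subtract the first component of the momentum equation in \eqref{eq:whole} from the energy equation and use $\divv u=\divv w=0$. This gives
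\begin{equation}\label{eq:J}
\partial_1\tfrac12|w|^2+\divv J=\mathfrak f_1-\nu .
\end{equation}
Test with $\chi_{L,W}$ and let first $L\to\infty$, then $W\to\infty$. The first term is at most $CL^{-1}(LW^2)^{1/3}\|w\|_{L^3}^2$, and the second at most $C(L^{-1}+W^{-1})\|J\|_{L^1}$. Hence $\nu(\overline\Omega)=F_1$.

Now suppose $F_1=0$, so that $\nu=0$. Let $h=h(x_1)$ be smooth with $h(0)=0$, $0\le h'\le1$ and $h'$ compactly supported. Testing \eqref{eq:J} with $h\chi_{L,W}$ and taking the same limits, we obtain
\[
\int\tfrac12h'|w|^2\,dx=-\int h'J_1\,dx-\int h\,d\mathfrak f_1\le\|J\|_{L^1}+\int_{\partial\Omega}|P|\,dS .
\]
Letting $h'$ increase to $1$ shows $w\in L^2$. Thus $w\in L^{5/2}$, and $F=0$ by part (i).
\end{proof}

\appendix

\section{Definitions and the divergence equation}\label{sec:app}

\begin{definition}\label{def:sol}
A pair $(u,p)\in L^\infty(\Omega;\R^3\times\R)$ is a \emph{stationary dissipative flow} with wall pressure $P\in L^\infty(\partial\Omega)$ if there is a non-negative Radon measure $\nu$ on $\overline\Omega$ such that
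\begin{gather*}
\int_\Omega u\cdot\nabla\psi\,dx=0,\qquad
\int_\Omega(u\otimes u+p\id):\nabla\phi\,dx=\int_{\partial\Omega}P\,\phi\cdot n\,dS,\\
\int_\Omega\left(\tfrac12|u|^2+p\right)u\cdot\nabla\psi\,dx=\int\psi\,d\nu
\end{gather*}
for all $\psi\in C_c^\infty(\R^3)$ and $\phi\in C_c^\infty(\R^3;\R^3)$.

For a \emph{dissipative flow} on $(0,\infty)\times\Omega$ we require $u$, $p$ and $P$ to be bounded for bounded times, and we use test functions with compact support in $(0,\infty)\times\R^3$. All integrals then include time, and the last two identities contain the additional integrands $u\cdot\partial_t\phi$ and $\frac12|u|^2\partial_t\psi$ on the left. The flow has \emph{initial datum} $u_0$ if the identities hold for test functions supported in $[0,\infty)\times\R^3$ after adding $\int_\Omega u_0\cdot\phi(0)\,dx$ and $\int_\Omega\frac12|u_0|^2\psi(0)\,dx$ to the respective left-hand sides.
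\end{definition}

We use Bogovski\u{\i}'s theorem in the following form, see \cite[Section III.3]{Galdi}. Let $O$ be a smooth bounded connected open set, $1<r<\infty$ and $j\ge0$. Then the divergence has a bounded linear right inverse from the functions in $W^{j,r}_0(O)$ with zero integral to $W_0^{j+1,r}(O)$. If $O$ is a ball, one operator serves for all $j$.

We also need an algebraic identity. If $c_{ijk}=-c_{jik}$, then
\begin{equation}\label{eq:Sigma}
\Sigma(c)_{ij}:=\partial_k(c_{ikj}+c_{jki})\quad\text{is symmetric, and}\quad\partial_j\Sigma(c)_{ij}=\partial_j\partial_kc_{ijk}.
\end{equation}
The next lemma is well known; compare \cite{IO} for a related operator.

\begin{lemma}\label{lem:symdiv}
Let $N=\{|x|<r\}\setminus B$ with $r\ge1$, and let $f\in L^6(N;\R^3)$ have zero force and torque. There is a symmetric $S\in W_0^{1,6}(N)$, depending linearly on $f$, with $\divv S=f$. Its extension by zero is continuous and satisfies $|S|\le C\|f\|_{L^6}\dist(\cdot,\partial N)^{1/2}$.
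\end{lemma}

\begin{proof}
Solve $\divv T=f$ with $T\in W_0^{1,6}(N)$. Since $\int T_{ij}\,dx=-\int x_jf_i\,dx$ and the torque vanishes, the antisymmetric part $T^a$ has zero integral. Solve $\partial_kc_{ijk}=T^a_{ij}$ with $c\in W_0^{2,6}(N)$ antisymmetric in $i,j$, and set $S:=T-T^a+\Sigma(c)$. Morrey's inequality gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:redis}
Let $\cU\subset\R^3$ be open and connected. Let $D\in L^1(\cU)\cap L^\infty_{loc}(\cU)$ be non-negative outside a compact subset of $\cU$, with $\int D\,dx>0$. Then $\divv Y\le D$ for some continuous $Y\in W^{1,6}(\cU)$ with compact support in $\cU$.

Suppose that $D$ is continuous on $[0,\infty)\times\cU$ and satisfies these assumptions for every $t$, with a compact set that is locally independent of $t$. Then $Y$ can be chosen continuous in $(t,x)$, supported in a compact set that is locally independent of $t$.
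\end{lemma}

\begin{proof}
Choose a smooth connected open set $O\Subset\cU$ which contains the compact set and is so large that the average $D_O$ of $D$ over $O$ is positive. Solve $\divv Y=D-D_O$ with $Y\in W^{1,6}_0(O)$. Then $D-\divv Y$ equals $D_O$ in $O$ and $D$ outside $O$. In the second situation the same $O$ works on a neighbourhood of any given time. We combine the resulting fields with a partition of unity in $t$.
\end{proof}

\end{document}
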